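\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\allowdisplaybreaks

\begin{document}
\title[Porous medium equations with space-time white noise]{The threshold for pathwise uniqueness in the Dirichlet problem for porous medium equations with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

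\begin{abstract}
We study the equation $\partial_tu=\partial_x^2u^m+f+\sigma(x,u)\dot W$ on an interval, where $\dot W$ is space-time white noise. For non-negative data we prove existence, pathwise uniqueness and $L_1$-stability when $\sigma$ is $3/4$-H\"older continuous in $u$ and is $O(|u|^{(m+2)/4})$ at zero. The exponent $(m+2)/4$ is optimal for every $m\ge1$: below it, we construct different non-negative solutions with the same data and the same noise. In particular, the equation with the linear noise $u\dot W$ is well posed for all non-negative data if and only if $m\le2$. The main tool is an It\^o inequality for a regularized $L_1$-norm defined by a double obstacle problem.
\end{abstract}

\maketitle

\section{Introduction}

Let $D=(0,1)$, $m\ge1$ and $\Phi(r)=|r|^{m-1}r$. We consider the Dirichlet problem
\begin{equation}\label{eq:main}
\begin{aligned}
\dd u(t,x)&=\big(\partial_x^2\Phi(u)+f(t,x)\big)\dd t+\sigma(x,u)\,\dd W,\quad (t,x)\in(0,T)\times D;\\
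u(0,x)&=\xi(x),\quad x\in D;\\
u(t,x)&=0,\quad (t,x)\in[0,T]\times\partial D.
\end{aligned}
\end{equation}
Here $W$ is a cylindrical Wiener process on $L_2(D)$, defined on a stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ satisfying the usual conditions. Thus the noise is white in space as well as in time.

The model case is
\begin{equation}\label{eq:model}
\partial_tu=\partial_x^2u^m+f+u^\gamma\dot W,\qquad u\ge0 .
\end{equation}
It describes a density which moves according to Darcy's law (see \cite{Vaz}), is supplied at the rate $f\ge0$, and is created and destroyed at random. The value $\gamma=1$ corresponds to a random environment, and $\gamma=1/2$ to branching. We show that for $1/2\le\gamma<(m+1)/2$, pathwise uniqueness holds for all non-negative data $(\xi,f)$ if and only if
\[
\gamma\ge\frac{m+2}{4}.
\]

For noise that is regular in space, stochastic nonlinear diffusion equations have been solved by the variational method in $H^{-1}$ (cf. \cite{RRW,BDPR}), and by entropy or kinetic methods (cf. \cite{DGG19,DG,FG}). For the Dirichlet problem, \cite{DGT} obtained weighted $L_1$-estimates with multiplicative noise, while \cite{DLW,Cli,Pop} treated conservative noise. Our starting point is the work of Du, Liu and Wang \cite{DLW}, who proved unweighted $L_1$-stability of non-negative entropy solutions. They ask how the regularity of the noise coefficient can be lowered, and suggest that unweighted estimates should also hold for the noise $\sigma(x,u)\dd W$. We consider the latter type of noise with no spatial regularity at all.

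In this case the entropy formulation breaks down, because the It\^o correction of $\int\eta(u)\dd x$ is infinite. The closest result for $m>1$ is due to Dareiotis, Gerencs\'er and Gess \cite{DGG21}, who constructed martingale solutions of \eqref{eq:main} with $f=0$. Monotonicity in $H^{-1}$ gives uniqueness if $\sigma$ is a Lipschitz function of $|u|^{(m-1)/2}u$ with a small constant. This requires $\gamma=(m+1)/2$ in \eqref{eq:model}. We know of no uniqueness result for the linear noise $u\dot W$ with any $m>1$.

More is known for the heat equation on the line, that is, for $m=1$. Mytnik and Perkins \cite{MP} proved pathwise uniqueness when $\sigma$ is H\"older continuous with an exponent larger than $3/4$. Mueller, Mytnik and Perkins \cite{MMP} showed that it fails for signed solutions below $3/4$. For non-negative solutions with a source, non-uniqueness was proved in \cite{BMP} for $\gamma<1/2$ and in \cite{Chen} for $\gamma=1/2$. These works use the heat kernel or the branching property, and neither is available for $m>1$. For $m=1$, our arguments give short proofs on an interval which cover the endpoint $3/4$ for uniqueness, and the whole range $1/2\le\gamma<3/4$ for non-negative counterexamples.

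The proof of well-posedness has two steps:
\begin{enumerate}
\item $L_1$-estimates. We replace the Yamada--Watanabe approximation \cite{YW} of $\|w^+\|_{L_1}$ by its Moreau--Yosida regularization in $H^{-1}$. The gradient of this functional solves a double obstacle problem. The dissipation and the It\^o correction then act on the same set, and can be compared pointwise.
\item Approximation. We compare two solutions through a third process, which an additional source keeps away from the degenerate value $0$. The total mass of this source can be made small when $\gamma\ge(m+2)/4$.
\end{enumerate}
The use of the resolvent of the Laplacian goes back to Brezis and Crandall \cite{BC}. The regularity and differentiability properties of obstacle problems behind the first step are classical \cite{BS,Mig}, and we prove what we need of them. For non-uniqueness, we borrow from \cite{BMP,MMP,Chen} the idea of replacing a source by many small point masses. Those papers track the interaction of two populations. We use many copies of the solution and a second moment bound, so that no interaction has to be analysed.

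Section~\ref{sec:results} states the results. Section~\ref{sec:L1} proves the It\^o inequality and the $L_1$-estimates, and Section~\ref{sec:approx} constructs the comparison processes. Well-posedness is proved in Section~\ref{sec:wp} and non-uniqueness in Section~\ref{sec:non}. Two auxiliary lemmas are postponed to Section~\ref{sec:aux}.

We use the following notation. Put $\Omega_T=\Omega\times[0,T]$, with the predictable $\sigma$-field, and $D_T=[0,T]\times D$. We write $\int_x$ and $\int_{t,x}$ for integrals over $D$ and $D_T$, and $|S|$ for the $\PP\otimes\dd t\otimes\dd x$-measure of a set $S$. The inner product of $L_2(D)$ and its extensions by duality are denoted by $(\cdot,\cdot)$, and $\|w\|_{-1}^2=(w,(-\partial_x^2)^{-1}w)$ defines the norm of $H^{-1}$. For $\ell>0$, let
\[
R_\ell=(1-\ell^2\partial_x^2)^{-1},\qquad \|\phi\|_{\ell}^2=\int_x\big(\phi^2+\ell^2|\phi'|^2\big).
\]
All inverses are taken with the Dirichlet condition. We have $0\le R_\ell1\le1$, and the kernel of $R_\ell$ satisfies $0\le R_\ell(x,y)\le(2\ell)^{-1}$.

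\section{Weak formulation and main results}\label{sec:results}

Set $\Psi(r)=|r|^{(m-1)/2}r$ and $\Theta(r,s)=(r-s)(\Phi(r)-\Phi(s))$. With constants depending only on $m$,
\begin{equation}\label{eq:Theta}
\Theta(r,s)\asymp|\Psi(r)-\Psi(s)|^2\asymp(|r|+|s|)^{m-1}|r-s|^2\ge|r-s|^{m+1}.
\end{equation}

\begin{assumption}\label{as:growth}
The function $\sigma:D\times\mathbb R\to\mathbb R$ is measurable in $x$ and continuous in $r$. For some $K\ge1$, we have $|\sigma(x,r)|^2\le K+|r|^{m+1}$.
\end{assumption}

Let $p,h\in L_{(m+1)/m}(\Omega_T\times D)$ and $g\in L_2(\Omega_T\times D)$. We write
\begin{equation}\label{eq:ito}
\dd w=(\partial_x^2p+h)\dd t+g\,\dd W
\end{equation}
if $w\in L_{m+1}(\Omega_T\times D)$ is a continuous adapted $H^{-1}$-valued process, $\E\|w(0)\|_{-1}^2<\infty$, and
\[
(w(t),\phi)=(w(0),\phi)+\int_0^t\big[(p,\phi'')+(h,\phi)\big]\dd s+\int_0^t(g\phi,\dd W)
\]
for all $\phi\in C^2(\overline D)$ vanishing on $\partial D$. This includes the boundary condition $p=0$ in the weak sense.

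\begin{defn}
Let $\xi\in L_2(\Omega,\mathcal F_0;L_2(D))$ and $f\in L_\infty(D_T)$. A solution of the problem $\Pi(\xi,f)$ is a process $u$ with $u(0)=\xi$ that satisfies \eqref{eq:ito} with $p=\Phi(u)$, $h=f$ and $g=\sigma(x,u)$.
\end{defn}

No entropy condition and no sign are imposed on $u$. Data $(\xi,f)$ are always taken from the spaces in this definition.

\begin{assumption}\label{as:reg}
For all $x\in D$,
\begin{align}
|\sigma(x,r)-\sigma(x,s)|^2&\le K\big(|r-s|^{3/2}+\Theta(r,s)\big),&&r,s\in\mathbb R,\label{eq:holder}\\
|\sigma(x,r)|&\le K|r|^{(m+2)/4},&&|r|\le1.\label{eq:zero}
\end{align}
\end{assumption}

On bounded sets, \eqref{eq:holder} is $3/4$-H\"older continuity. Both assumptions hold for $\sigma=c|r|^\gamma$ with any $c$ and $(m+2)/4\le\gamma<(m+1)/2$.

\begin{thm}\label{thm:main}
Let Assumptions \ref{as:growth} and \ref{as:reg} hold, and let $\xi\ge0$ and $f\ge0$. Then
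\begin{enumerate}[label=(\roman*)]
\item on every stochastic basis, $\Pi(\xi,f)$ has exactly one solution $u$;
\item $u\ge0$ almost everywhere;
\item if $\tilde u$ solves $\Pi(\tilde\xi,\tilde f)$ with $\tilde\xi,\tilde f\ge0$, then for almost all $t$,
\begin{equation}\label{eq:L1}
\E\|(u(t)-\tilde u(t))^+\|_{L_1(D)}\le\E\|(\xi-\tilde\xi)^+\|_{L_1(D)}+\int_0^t\|(f-\tilde f)^+\|_{L_1(D)}\dd s .
\end{equation}
\end{enumerate}
\end{thm}

The exponent in \eqref{eq:zero} cannot be lowered.

\begin{thm}\label{thm:non}
Let $\sigma(x,r)=|r|^\gamma$ with $1/2\le\gamma<(m+2)/4$. For every sufficiently small constant $\kappa>0$, there is a stochastic basis on which $\Pi(0,\kappa)$ has two non-negative solutions that are driven by the same noise and differ with positive probability.
\end{thm}

Taking $\gamma=1$ in the two theorems gives the following.

\begin{cor}
For $\sigma(x,r)=r$, pathwise uniqueness holds for all non-negative data $(\xi,f)$ if and only if $m\le2$.
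\end{cor}

Our last result allows signed data, and coefficients that do not vanish at zero.

\begin{thm}\label{thm:signed}
Let Assumption \ref{as:growth} hold, and suppose that
\[
|\sigma(x,r)-\sigma(x,s)|^2\le K\big(\Theta(r,s)^{3/4}+\Theta(r,s)\big).
\]
Then \eqref{eq:L1} holds for any two solutions, with data of arbitrary sign. In particular, pathwise uniqueness holds.
\end{thm}

\begin{rem}
Subject to Assumption \ref{as:growth}, Theorem \ref{thm:signed} covers all Lipschitz coefficients if $m\le5/3$, and all $3/4$-H\"older coefficients if $m=1$. It covers $|r|^\gamma$ for $\gamma\ge3(m+1)/8$, and we do not claim that this exponent is optimal when $m>1$. Theorem \ref{thm:non} uses the source. It does not decide uniqueness of non-negative solutions below the threshold when $f=0$, a question which includes the equation of super-Brownian motion.
\end{rem}

We end the section with two energy identities. By It\^o's formula for the square of the norm \cite[Theorem 4.2.5]{LR}, a process satisfying the weak formulation of \eqref{eq:ito} for almost all $(\omega,t)$ has a continuous $H^{-1}$-valued version. This version has $\E\sup_t\|w\|_{-1}^2<\infty$, and, up to martingales,
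\begin{align}
\dd\|w\|_{-1}^2&=\Big[-2(p,w)+2(h,(-\partial_x^2)^{-1}w)+\int_xx(1-x)g^2\Big]\dd t,\label{eq:energy}\\
\ell^2\dd(w,R_\ell w)&=\Big[-2(p,w-R_\ell w)+2\ell^2(h,R_\ell w)+\ell^2\int_xR_\ell(x,x)g^2\Big]\dd t.\label{eq:energyl}
\end{align}

\section{A regularized norm and \texorpdfstring{$L_1$}{L1}-estimates}\label{sec:L1}

We first explain the choice of the functional. Let $w$ be the difference of two solutions. Since $\Phi$ is nonlinear, the only sign information on the drift in \eqref{eq:ito} is the pointwise inequality $pw\ge0$. This is lost if one mollifies $w$ before applying a convex function. The functional $(w,R_\ell w)$ does produce the term $-pw$. However, by \eqref{eq:energyl} it also produces $p\,R_\ell w$, which is of the same size. We keep the good term and make the other one small by constraining the gradient of the functional to lie in $[0,1]$.

\subsection{The It\^o inequality}

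Let $\mathcal K=\{\phi\in H_0^1:0\le\phi\le1\}$. For $\alpha,\ell>0$ and $w\in H^{-1}$, define
\[
\V(w)=\max_{\phi\in\mathcal K}\Big\{(w,\phi)-\frac\alpha2\|\phi\|_\ell^2\Big\}.
\]
From now on, $\phi$ denotes the unique maximizer. Testing with $R_\ell\one_{w>0}\in\mathcal K$ shows that, for $w\in L_1(D)$,
\begin{equation}\label{eq:VL1}
\|w^+\|_{L_1}-\|w-R_\ell w\|_{L_1}-\frac\alpha2\le\V(w)\le\|w^+\|_{L_1}.
\end{equation}
For general $w\in H^{-1}$ we read $\|w^+\|_{L_1}$ as $\sup_{\psi\in\mathcal K}(w,\psi)$. Then $0\le\V(w)\le\|w^+\|_{L_1}$ still holds.

\begin{lem}\label{lem:ito}
If $w\in L_{m+1}(D)$, then $\phi''\in L_{m+1}(D)$. Put
\[
\OO=\{x\in D:\ \alpha(\phi-\ell^2\phi'')=w\}.
\]
Almost everywhere outside $\OO$, we have $\phi''=0$, and either $\phi=1$ or $w<0$. If $w$ is a process satisfying \eqref{eq:ito}, then for all $t$,
\begin{equation}\label{eq:itoV}
\E\V(w(t))\le\E\V(w(0))+\E\int_0^t\Big[(p,\phi'')+(h,\phi)+\frac1{4\alpha\ell}\int_{\OO}g^2\dd x\Big]\dd s .
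\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: penalization.} Let $j(r)=\operatorname{dist}(r,[0,1])^4$ and
\[
\V_N(w)=\max_{\psi\in H_0^1}\Big\{(w,\psi)-\frac\alpha2\|\psi\|_\ell^2-N\int_xj(\psi)\Big\}.
\]
The maximizer $\phi_N$ solves
\begin{equation}\label{eq:EL}
\alpha(\phi_N-\ell^2\phi_N'')+\lambda_N=w,\qquad\lambda_N=Nj'(\phi_N).
\end{equation}
Comparison with $\psi=0$ gives $\|\phi_N\|_\ell^2+N\int_xj(\phi_N)\le C\|w\|_{-1}^2$. By weak lower semicontinuity, $\V_N(w)\downarrow\V(w)$ and $\phi_N\to\phi$ weakly in $H_0^1$, hence uniformly.

Let $w\in L_{m+1}(D)$. Testing \eqref{eq:EL} with $\Phi(\lambda_N)$ and with $\Phi(\phi_N)$, we find that $\lambda_N$ and $\alpha\phi_N$ are bounded in $L_{m+1}$ by $\|w\|_{L_{m+1}}$. Hence
\begin{equation}\label{eq:W2p}
\alpha\|\phi_N\|_{L_{m+1}}+\alpha\ell^2\|\phi_N''\|_{L_{m+1}}\le4\|w\|_{L_{m+1}}.
\end{equation}
Therefore $\phi_N''\to\phi''$ and $\lambda_N\to\lambda\coloneqq w-\alpha(\phi-\ell^2\phi'')$ weakly in $L_{m+1}$. By uniform convergence, $\lambda=0$ on $\{0<\phi<1\}$ and $\lambda\le0$ on $\{\phi<1\}$. Also $\phi''=0$ almost everywhere on each level set of $\phi$. Since $\OO=\{\lambda=0\}$, this proves the first assertions.

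\emph{Step 2: the Hessian.} As $H_0^1\subset C(\overline D)$, the left side of \eqref{eq:EL} is a $C^2$ map from $H_0^1$ to $H^{-1}$. Its derivative is uniformly coercive, and its second derivative is bounded on bounded sets. By the inverse function theorem, $\V_N\in C^2(H^{-1})$, and its derivatives are Lipschitz on bounded sets. They are
\[
D\V_N(w)=\phi_N,\qquad D^2\V_N(w)=\big(\alpha(1-\ell^2\partial_x^2)+Nj''(\phi_N)\big)^{-1}.
\]
Let $G_N(x,y)$ be the kernel of the last operator. Since $j''\ge0$, we have $0\le G_N(x,x)\le(2\alpha\ell)^{-1}$. We claim that, for $w\in L_{m+1}(D)$,
\begin{equation}\label{eq:Gzero}
G_N(x,x)\to0\quad\text{for almost all }x\notin\OO .
\end{equation}
Let $x$ be a density point of $\{\lambda\ne0\}$, and put $\psi_N=G_N(x,\cdot)$. Then
\[
\alpha\|\psi_N\|_\ell^2+N\int_Dj''(\phi_N)\psi_N^2=G_N(x,x)\le C,
\]
so $(\psi_N)$ is precompact in $C(\overline D)$. The functions $d_N=\operatorname{dist}(\phi_N,[0,1])$ tend to zero uniformly, and $\lambda_N^2\le d_N|\lambda_N|\,Nj''(\phi_N)$. By the Cauchy--Schwarz inequality,
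\[
\int_D|\lambda_N\psi_N|\le C\Big(\int_Dd_N|\lambda_N|\Big)^{1/2}\to0 .
\]
Thus every limit point $\psi$ of $(\psi_N)$ satisfies $\lambda\psi=0$ almost everywhere. By continuity $\psi(x)=0$, which proves \eqref{eq:Gzero}.

\emph{Step 3: It\^o's formula.} For $\eta>0$, the process $R_\eta w$ is an It\^o process in $H^{-1}$, with drift $\partial_x^2R_\eta p+R_\eta h$. Apply the Hilbert space It\^o formula to $\V_N(R_\eta w)$ and take expectations. The stochastic integral is a martingale, because $\|\phi_N\|_{L_\infty}\le C\|w\|_{-1}$.

Now let $\eta\to0$. For almost all $(\omega,t)$, we have $R_\eta w\to w$ in $L_{m+1}$, and $R_\eta p\to p$, $R_\eta h\to h$ in $L_{(m+1)/m}$. The noise coefficients converge as Hilbert--Schmidt operators from $L_2$ to $H^{-1}$. By \eqref{eq:EL}, the maximizers and their second derivatives converge in $L_{m+1}$. Dominated convergence, based on \eqref{eq:W2p}, gives
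\[
\E\V_N(w(t))=\E\V_N(w(0))+\E\int_0^t\Big[(p,\phi_N'')+(h,\phi_N)+\frac12\int_xG_N(x,x)g^2\Big]\dd s .
\]
Finally let $N\to\infty$, using \eqref{eq:W2p}, \eqref{eq:Gzero} and the bound on $G_N(x,x)$.
\end{proof}

Since $\phi\ge0$ vanishes on $\partial D$, we always have
\begin{equation}\label{eq:bdry}
(1,\phi'')=\phi'(1)-\phi'(0)\le0 .
\end{equation}

\subsection{\texorpdfstring{$L_1$}{L1}-estimates}

\begin{prop}\label{prop:L1}
Let $u,v\in L_{m+1}(\Omega_T\times D)$ and let $c\ge0$ be a constant. Suppose that $w=u-v$ satisfies \eqref{eq:ito} with $p=\Phi(u)-\Phi(v)+c$. Put
\[
\mathcal D(\ell)=\E\int_{t,x}\big(\ell g^2-2\Theta(u,v)\big)^+ .
\]
Let $\varepsilon,\ell\in(0,1]$ and $\alpha=\varepsilon\ell^2$. Then, for almost all $t$,
\[
\E\|w^+(t)\|_{L_1}\le\E\|w^+(0)\|_{L_1}+\E\int_0^t(h,\phi)\dd s+\E\|w(t)-R_\ell w(t)\|_{L_1}+C\varepsilon+\frac{\mathcal D(\ell)}{\varepsilon\ell^4}.
\]
The constant $C$ depends only on $m$, $T$ and a bound for $u$ and $v$ in $L_{m+1}(\Omega_T\times D)$.
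\end{prop}

\begin{proof}
Write $q=\Phi(u)-\Phi(v)$, so that $qw=\Theta(u,v)$. By \eqref{eq:bdry} and Lemma \ref{lem:ito},
\[
(p,\phi'')\le(q,\phi'')=\frac1{\alpha\ell^2}\int_\OO\big(\alpha q\phi-\Theta(u,v)\big)\dd x .
\]
Distinguishing the cases $|w|\ge2\alpha$ and $|w|<2\alpha$, we get
\[
\alpha|q|\le\tfrac12\Theta(u,v)+C\alpha^2(|u|+|v|)^{m-1}.
\]
Hence
\[
(p,\phi'')+\frac1{4\alpha\ell}\int_\OO g^2\dd x\le\frac{C\alpha}{\ell^2}\int_x(|u|+|v|)^{m-1}+\frac1{4\alpha\ell^2}\int_x\big(\ell g^2-2\Theta(u,v)\big)^+ .
\]
Insert this into \eqref{eq:itoV} and use \eqref{eq:VL1}.
\end{proof}

\begin{cor}\label{cor:kato}
In Proposition \ref{prop:L1}, suppose that $g^2\le L(\Theta(u,v)^{3/4}+\Theta(u,v))$ for a constant $L$. Then, for almost all $t$,
\[
\E\|w^+(t)\|_{L_1}\le\E\|w^+(0)\|_{L_1}+\E\int_0^t\int_xh^+\one_{w\ge0}\,\dd s .
\]
\end{cor}

\begin{proof}
If $L\ell\le1$, then
\[
(\ell g^2-2\Theta)^+\le(L\ell\,\Theta^{3/4}-\Theta)^+\le(L\ell)^4\one_{0<\Theta<(L\ell)^4}.
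\]
Thus $\ell^{-4}\mathcal D(\ell)\to0$ as $\ell\to0$. Choose $\varepsilon=\varepsilon(\ell)\to0$ so slowly that $\varepsilon^{-1}\ell^{-4}\mathcal D(\ell)\to0$. By \eqref{eq:VL1},
\[
(w^-,\phi)\le\|w^+\|_{L_1}-\V(w)\to0 .
\]
So $\phi\to0$ in measure on $\{w<0\}$, and the assertion follows from Proposition \ref{prop:L1}.
\end{proof}

Theorem \ref{thm:signed} is the case $v=\tilde u$, $c=0$, $h=f-\tilde f$ of this corollary. If one of the two functions is zero, Lemma \ref{lem:ito} reaches the optimal exponent directly.

\begin{prop}\label{prop:pos}
Under the conditions of Theorem \ref{thm:main}, every solution of $\Pi(\xi,f)$ is non-negative.
\end{prop}

\begin{proof}
Assumption \ref{as:growth} and \eqref{eq:zero} give
\begin{equation}\label{eq:sigmabound}
|\sigma(x,r)|^2\le C\big(|r|^{(m+2)/2}+|r|^{m+1}\big).
\end{equation}
Apply \eqref{eq:itoV} to $w=-u$, with $\alpha\le1$ and $\ell=\delta\alpha^{m/2}$. As $\xi,f\ge0$,
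\[
\E\V(-u(t))\le\frac1{\delta^2\alpha^{m+1}}\E\int_{t,x}\Big(\alpha|u|^m-|u|^{m+1}+\frac\ell4|\sigma(x,u)|^2\Big)^+ .
\]
Fix $\delta$ small. By \eqref{eq:sigmabound}, the integrand vanishes if $u=0$ or $|u|\ge2\alpha$, and otherwise it is at most $C\alpha^{m+1}$. So the right side is at most $C\delta^{-2}|\{0<|u|<2\alpha\}|$. Let $\alpha\to0$ and use \eqref{eq:VL1}.
\end{proof}

\section{Approximation}\label{sec:approx}

Let $\sigma$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:non}. In both cases $\sigma(x,0)=0$. By \eqref{eq:Theta}, $\sigma$ is a uniformly continuous function of $z=\Psi(r)$, uniformly in $x$. Let $\sigma_n$ be its piecewise linear interpolation in $z$, with nodes $n^{-1}\mathbb Z$. Then $\varepsilon_n\coloneqq n^{-1}+\sup|\sigma_n-\sigma|\to0$, and
\begin{equation}\label{eq:sigman}
\sigma_n(x,0)=0,\qquad|\sigma_n(x,r)-\sigma_n(x,s)|^2\le L_n\Theta(r,s),\qquad|\sigma_n(x,r)|^2\le C+2|r|^{m+1}.
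\end{equation}
Under Assumption \ref{as:reg}, the bound \eqref{eq:sigmabound} holds for $\sigma_n$ uniformly in $n$, because $|r|^{(m+2)/4}$ is a concave function of $|z|$.

\begin{prop}\label{prop:solve}
Let $a\in[0,1]$, and let $\Gamma\subset\Omega_T\times D$ be predictable. Let $F=F(\omega,t,x,r)\ge0$ be predictable, bounded and non-increasing in $r$, with $|F(r)-F(s)|^2\le L\Theta(r,s)$. For every non-negative $v(0)\in L_2(\Omega,\mathcal F_0;H^{-1})$, the equation
\begin{equation}\label{eq:v}
\dd v=\big(\partial_x^2(\Phi(v)-\Phi(a))+F(v)\big)\dd t+\one_\Gamma\sigma_n(x,v)\,\dd W
\end{equation}
has a unique solution. It is non-negative and is non-decreasing with respect to $v(0)$.
\end{prop}

The term $\Phi(a)$ means that $v$ has the boundary value $a$.

\begin{proof}
Uniqueness and the comparison principle follow from Corollary \ref{cor:kato}. For existence we use the Krylov--Rozovskii theorem \cite[Theorem 4.2.4]{LR}: an equation in a Gelfand triple is uniquely solvable if its coefficients are hemicontinuous, weakly monotone, coercive, and of the corresponding growth.

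Fix $\ell$ with $L_n\ell\le1$. Take the triple based on $L_{m+1}\subset H^{-1}$, with the inner product $(\cdot,R_\ell\,\cdot)$ on $H^{-1}$. Put $v^0=0$, and let $v^{k+1}$ solve \eqref{eq:v} with the additional drift $\ell^{-2}(\Phi(v^k)-\Phi(v^{k+1}))$. To see that this equation is monotone, note that
\[
(q,(\partial_x^2-\ell^{-2})R_\ell w)=-\ell^{-2}(q,w).
\]
For two functions with difference $w$, the expression in the monotonicity condition is therefore at most
\[
\Big(-\frac2{\ell^2}+\frac{L_n}{2\ell}\Big)\int_x\Theta+2\Big(L\int_x\Theta\Big)^{1/2}\|R_\ell w\|_{L_2}\le-\frac1{\ell^2}\int_x\Theta+C(w,R_\ell w).
\]
This also gives coercivity. Hemicontinuity and growth are clear.

We claim that $v^k\le v^{k+1}$. By induction, the zero order drift of $v^k-v^{k+1}$ is non-positive on $\{v^k\ge v^{k+1}\}$. So the claim follows from Corollary \ref{cor:kato}, with $c=\Phi(a)$ for $k=0$ and $c=0$ afterwards.

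Hence $v^{k+1}\ge0$, and the additional drift contributes a non-positive term to \eqref{eq:energy}. With the last bound in \eqref{eq:sigman}, this shows that $(v^k)$ is bounded in $L_{m+1}(\Omega_T\times D)$. Being monotone, the sequence converges in that space, and its limit solves \eqref{eq:v}.
\end{proof}

The next estimate is where condition \eqref{eq:zero} enters the uniqueness proof. It is important that $\Lambda$ does not depend on $a$.

\begin{prop}\label{prop:neg}
Under Assumptions \ref{as:growth} and \ref{as:reg}, there is $\Lambda=\Lambda(m,K)$ with the following property. Let $v$ be as in Proposition \ref{prop:solve}, with $v(0)\ge a>0$, and with $F(r)\ge\Lambda\one_\Gamma$ for $r\le a$. Then $v>0$ almost everywhere on $\Gamma$, and
\[
\E\int_{t,x}\one_\Gamma\,v^{-3(m-1)}\le C(a,m,T).
\]
\end{prop}

\begin{proof}
Put $P(b)=|\Gamma\cap\{v<b\}|$. Fix $b\in(0,a]$. We apply Lemma \ref{lem:ito} to $w=b-v$, with $\alpha=b$ and $\ell=\delta b^{m/2}$, where $\delta$ is small. Then $\V(w(0))=0$ and $p=\Phi(a)-\Phi(v)$.

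Let $\bar v=b(1-\phi)\in[0,b]$. On $\OO$ we have $b\ell^2\phi''=v-\bar v$. By \eqref{eq:bdry} and integration by parts,
\[
(\Phi(a)-\Phi(\bar v),\phi'')\le(\Phi(b)-\Phi(\bar v),\phi'')=-b\int_x\Phi'(\bar v)|\phi'|^2\le0 .
\]
Hence $(p,\phi'')\le-(b\ell^2)^{-1}\int_\OO\Theta(v,\bar v)\dd x$. Since $\V\ge0$, \eqref{eq:itoV} gives
\[
\E\int_{t,x}F(v)\phi+\frac1{b\ell^2}\E\int_{t,x}\one_\OO\Theta(v,\bar v)\le\frac1{4b\ell^2}\E\int_{t,x}\one_{\OO\cap\Gamma}\,\ell\,|\sigma_n(x,v)|^2 .
\]
Where $v\ge2b$, \eqref{eq:sigmabound} yields $\ell|\sigma_n|^2\le C\delta v^{m+1}\le C\delta\,\Theta(v,\bar v)$, so this part is absorbed on the left. Where $v<2b$, we have $\ell|\sigma_n|^2\le C\delta b^{m+1}$. Take $\Lambda=\delta^{-2}$. As $b\ell^2=\delta^2b^{m+1}$, we obtain
\[
\E\int_{t,x}\Big(\one_{\Gamma\cap\{v\le a\}}\,\phi+\one_\OO\,b^{-m-1}\Theta(v,\bar v)\Big)\le C\delta P(2b).
\]

Consider a point of $\Gamma$ with $v<b/2$. Either $\phi\ge1/4$, or $\phi<1/4$. In the second case $\bar v-v>b/4$, and the point lies in $\OO$ by Lemma \ref{lem:ito}, since $w>0$. In both cases the integrand is bounded below by a positive constant. Therefore
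\[
P(b/2)\le C\delta P(2b),\qquad 0<b\le a,
\]
with $C=C(m,K)$. Choose $\delta$ such that $C\delta\le4^{-3m}$. Iteration gives $P(b)\le C(a,m,T)\,b^{3m}$, and the assertions follow.
\end{proof}

\section{Existence and uniqueness}\label{sec:wp}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertion (ii) is Proposition \ref{prop:pos}. We prove \eqref{eq:L1} for any two solutions $u,\tilde u$ with non-negative data. This includes uniqueness.

\emph{Step 1: a common upper bound.} Let $\Gamma=\{u\vee\tilde u>0\}$. Since $\sigma(x,0)=0$, we may replace $\sigma$ by $\one_\Gamma\sigma$ in the equations for $u$ and $\tilde u$. Fix $a\in(0,1]$ and put $\zeta(r)=1\wedge(2-r)^+$. Let $v_n$ solve \eqref{eq:v} with
\[
v_n(0)=\xi\vee\tilde\xi\vee a,\qquad F(r)=f\vee\tilde f+\Lambda\one_\Gamma\,\zeta(r/a).
\]
This $F$ is admissible in Proposition \ref{prop:solve}, since it is Lipschitz in $r$ and constant for $r\le a$. We claim that
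\begin{equation}\label{eq:upper}
(u-v_n)^++(\tilde u-v_n)^+\to0\quad\text{in }L_1(\Omega_T\times D).
\end{equation}

By symmetry it suffices to treat $w=u-v_n$. Proposition \ref{prop:L1} applies with $c=\Phi(a)$, $h\le0$, $w(0)\le0$ and $g=\one_\Gamma(\sigma(x,u)-\sigma_n(x,v_n))$. Write $\Theta_n=\Theta(u,v_n)$. By \eqref{eq:Theta}, $v_n^{m-1}w^2\le C\Theta_n$. Thus \eqref{eq:holder} gives
\[
g^2\le k_n\Theta_n^{3/4}+2K\Theta_n+2\varepsilon_n^2,\qquad k_n=C\,\one_\Gamma\,v_n^{-3(m-1)/4}.
\]
For $\ell\le(2K)^{-1}$, it follows that
\[
\mathcal D(\ell)\le\mathcal D_n(\ell)+2T\varepsilon_n^2,\qquad\mathcal D_n(\ell)\coloneqq\E\int_{t,x}\big(\ell k_n\Theta_n^{3/4}-\Theta_n\big)^+ .
\]
For $y>0$ and $k\ge0$, we have $\int_0^\infty(\ell ky^{3/4}-y)^+\ell^{-5}\dd\ell=k^4/12$. So Proposition \ref{prop:neg} yields
\[
\int_0^\infty\frac{\mathcal D_n(\ell)}{\ell^4}\frac{\dd\ell}\ell\le\frac1{12}\E\int_{t,x}k_n^4\le C,
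\]
uniformly in $n$. Hence, for large $n$, there is $\ell_n\in[\varepsilon_n^{1/4},\varepsilon_n^{1/8}]$ with $\ell_n^{-4}\mathcal D_n(\ell_n)\le C/|\log\varepsilon_n|$. For this choice, $\ell_n\to0$ and $\ell_n^{-4}\mathcal D(\ell_n)\to0$.

By Lemma \ref{lem:apriori}, $v_n$ is bounded in $L_{m+1}(\Omega_T\times D)$, and $w-R_{\ell_n}w\to0$ in that space. Integrate the estimate of Proposition \ref{prop:L1} in $t$, and let $n\to\infty$ and then $\varepsilon\to0$. This proves \eqref{eq:upper}.

\emph{Step 2: the mass of the upper bound.} Fix $\ell>0$ and let $\chi=R_\ell1$. This function is concave, and $|\chi''|\le\ell^{-2}$. Denote the right side of \eqref{eq:L1} by $S(t)$. Testing the equation for $v_n-\tilde u$ with $\chi$ gives
\[
\E(v_n(t)-\tilde u(t),\chi)\le S(t)+a+\Lambda|\Gamma\cap\{v_n<2a\}|+\frac1{\ell^2}\E\int_{t,x}\Big(\Phi(a)+\big(\Phi(\tilde u)-\Phi(v_n)\big)^+\Big).
\]
By \eqref{eq:upper} and dominated convergence, $(\Phi(\tilde u)-\Phi(v_n))^+\to0$ in $L_1$. Also by \eqref{eq:upper},
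\[
\limsup_{n\to\infty}|\Gamma\cap\{v_n<2a\}|\le|\{0<u\vee\tilde u<3a\}| .
\]
Finally, $(u-\tilde u)^+\le v_n-\tilde u+(u-v_n)^++(\tilde u-v_n)^+$. Letting $n\to\infty$ along a subsequence, we get, for almost all $t$,
\[
\E\big((u(t)-\tilde u(t))^+,\chi\big)\le S(t)+a+\Lambda|\{0<u\vee\tilde u<3a\}|+T\ell^{-2}a^m .
\]
Let $a\to0$ and then $\ell\to0$. Since $\Lambda$ is independent of $a$, this proves \eqref{eq:L1}.

\emph{Step 3: existence.} Let $u_n$ solve \eqref{eq:v} with $a=0$, $\Gamma=\Omega_T\times D$, $F=f$ and $u_n(0)=\xi$. By Lemma \ref{lem:compact}, any pair of subsequences of $(u_n)$ has a further subsequence that converges in law to a pair of solutions with the same data and noise. By uniqueness, the limit law is carried by the diagonal. According to \cite[Lemma 1.1]{GK}, this property is equivalent to convergence of $(u_n)$ in probability, here in $L_{m+1}(D_T)$. The limit belongs to $L_{m+1}(\Omega_T\times D)$ by Fatou's lemma, and it solves $\Pi(\xi,f)$.
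\end{proof}

\section{Non-uniqueness below the threshold}\label{sec:non}

In this section $\sigma=|r|^\gamma$ with $1/2\le\gamma<(m+2)/4$. Then $\theta\coloneqq m+1-2\gamma$ satisfies $2\theta>m$.

The idea is as follows. We call a small point mass $\mu$ a seed. A seed grows to a fixed size with probability of order $\mu$. Below the threshold, these events are only weakly correlated, so among $1/\mu$ seeds one grows with a fixed positive probability. We divide the seeds into many families, each approximating the small source $\kappa$. If all the families led to the same solution, that solution would be large too often.

For $j\ge1$, define a mass, a height, a length and a time by
\[
\mu_j=2^{-j},\qquad a_j=\mu_j^{1/(1+\theta)},\qquad\ell_j=a_j^\theta,\qquad t_j=a_j^{1-m}\ell_j^2 .
\]
They satisfy
\begin{equation}\label{eq:scales}
\mu_j=a_j\ell_j,\qquad t_j\ell_ja_j^{2\gamma}=\mu_j^2,\qquad t_j\ell_j/\mu_j=a_j^{2\theta-m}.
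\end{equation}
Put $\beta_j=\mu_j^{-\varepsilon}$, $r_j=\beta_j^4\ell_j$ and $T_j=\beta_j^{10\gamma-3}t_j$. Since $2\theta>m$, we can fix $\varepsilon>0$ so small that $r_j$ and $T_j$ decrease geometrically and
\begin{equation}\label{eq:summable}
\sum_jT_jr_j/\mu_j<\infty .
\end{equation}
Let $\overline T_j=\sum_{i\ge j}T_i\le CT_j$. We take $J$ so large that $\overline T_J\le T/2$ and $r_J\le1/8$. For $n>J$, let $\hat\sigma_n$ be one of the interpolations of Section \ref{sec:approx} with $|\hat\sigma_n-\sigma|\le\mu_n$.

\subsection{The growth of seeds}

Fix $(s,y)\in[0,T/2]\times[1/4,3/4]$. Let $v$ be the solution, given by Proposition \ref{prop:solve}, of
\[
\dd v=\partial_x^2v^m\dd t+\hat\sigma_n(v)\,\dd W\quad\text{for }t\ge s,\qquad v(s)=\mu_n\delta_y .
\]
Note that $\delta_y\in H^{-1}$. Define the martingale $M_t=\mu_n+\int_s^t(\hat\sigma_n(v),\dd W)$. Testing with the concave function $R_\ell1$ and letting $\ell\to0$, we get $0\le(v(t),1)\le M_t$.

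Fix a smooth even function $\chi$, supported in $[-1,1]$ and non-increasing on $[0,1]$, with $\chi(0)=1$. Put $\chi_j(x)=\chi((x-y)/r_j)$. We follow $v$ through stages $j=n,n-1,\dots,J+1$. Stage $j$ begins with $M=\mu_j$, and stage $n$ begins at time $s$. Let $\chi_*=\chi_j$ during stage $j$, and put
\[
Y_t=\mu_n+\int_s^t(\chi_*\hat\sigma_n(v),\dd W),\qquad A_t=\int_s^t(v^m,|\chi_*''|)\,\dd t' .
\]
Stage $j$ ends as soon as one of the following happens:
\begin{enumerate}[label=(\alph*)]
\item $M=\mu_j/\beta_j$;
\item the stage has lasted for the time $T_j$;
\item $Y-A=M/2$;
\item $M=2\mu_j$.
\end{enumerate}
In cases (a), (b) and (c), the seed \emph{fails}. Otherwise stage $j-1$ begins or, if $j=J+1$, the seed \emph{succeeds}. Let $\tau$ be the time of failure or success, and let $E$ be the event of success. Since $\chi_*$ increases from one stage to the next, the equation for $v$ gives
\begin{equation}\label{eq:chain}
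M/2\le Y-A\le(v,\chi_*)\le(v,1)\le M\quad\text{on }[s,\tau].
\end{equation}

\begin{lem}\label{lem:one}
If $J$ is large, then $\mu_n/(2\mu_J)\le\PP(E)\le\mu_n/\mu_J$ for all $n>J$ and all $(s,y)$.
\end{lem}

\begin{proof}
The non-negative martingale $M$ reaches $\mu_j$ with probability at most $\mu_n/\mu_j$. This gives the upper bound, and it also bounds the probability that stage $j$ begins.

Condition on the past at the beginning of stage $j$. We write $\E_j$ for the conditional expectation and $\iint$ for the space-time integral over the stage, and drop the index $j$ from the scales. Constants will not depend on $j$, $J$ or $n$. As $M\le2\mu$ during the stage,
\begin{equation}\label{eq:QV}
\E_j\iint\hat\sigma_n(v)^2\le3\mu^2,\qquad\text{and hence}\qquad\E_j\iint v^{2\gamma}\le C\mu^2 .
\end{equation}
By \eqref{eq:chain}, $v$ has mass at least $\mu/(2\beta)$ in an interval of length $2r$. In case (b), Jensen's inequality and \eqref{eq:scales} give
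\[
\iint v^{2\gamma}\ge T_j\Big(\frac\mu{2\beta}\Big)^{2\gamma}(2r)^{1-2\gamma}=c\beta\mu^2 .
\]
So (b) has conditional probability at most $C/\beta$.

Next we estimate $A$. During the stage, $R_\ell v\le M/(2\ell)\le a$. At its beginning, $(v,R_\ell v)\le\mu^2/(2\ell)$. Thus \eqref{eq:energyl} and \eqref{eq:QV} give $\E_j\iint v^m(v-a)\le\ell\mu^2$. Since $v-a\ge a-2a\one_{v\le2a}$,
\[
\E_j\iint v^m\le\mu\ell^2+2\,\E_j\iint v^m\one_{v\le2a}.
\]
If $\gamma\le1$, the last term is at most $Ca^{m-1}\mu T_j\le C\beta^7\mu\ell^2$. If $\gamma>1$, then $m>2$ and $m>2\gamma$. In that case \eqref{eq:QV} bounds the last term by $Ca^{m-2\gamma}\mu^2=C\mu\ell^2$. As $|\chi_j''|\le C\beta^{-8}\ell^{-2}$, the increment of $A$ over the stage has conditional expectation at most $C\mu/\beta$.

Summing over the stages, we obtain
\[
\E A_\tau+\E\big[M_\tau;\text{ failure by (a) or (b)}\big]\le C\sum_{j>J}\frac{\mu_n}{\mu_j}\cdot\frac{\mu_j}{\beta_j}.
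\]
By \eqref{eq:chain}, $(M-Y+A)_\tau\ge0$. This variable has expectation $\E A_\tau$, and it equals $M_\tau/2$ in case (c). Therefore
\[
\mu_n=\E M_\tau\le\mu_J\PP(E)+C\mu_n\sum_{j>J}\beta_j^{-1}.
\]
For large $J$, the last term is at most $\mu_n/2$.
\end{proof}

From now on $J$ is fixed. Consider a second seed $(s',y')$, evolving by itself under the same noise, and mark its objects with a prime. Put $B_j=[s,s+\overline T_j]\times[y-r_j,y+r_j]$.

\begin{lem}\label{lem:two}
Let $J\le j\le n$. If $B_j\cap B_j'=\emptyset$ or $j=n$, then $\PP(E\cap E')\le4\mu_n^2/(\mu_j\mu_J)$.
\end{lem}

\begin{proof}
For $j=n$ this follows from Lemma \ref{lem:one}. Otherwise, let $\rho$ be the minimum of $\tau$ and the first time at which $M=\mu_j$. Extend $Y$ by the constant $\mu_n$ before time $s$, and stop it at $\rho$. The integrand of this square integrable martingale is supported in $B_j$. Hence the two stopped martingales are orthogonal, and $\E[Y_\rho Y'_{\rho'}]=\mu_n^2$. By \eqref{eq:chain}, $Y_\rho\ge M_\rho/2\ge0$. So
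\[
\PP\big(M_\rho=M'_{\rho'}=\mu_j\big)\le4\mu_n^2/\mu_j^2 .
\]
On this event, one of $M$ and $M'$ first reaches $\mu_j$ at the time $\rho\vee\rho'$. Its conditional probability of going on to reach $\mu_J$ is at most $\mu_j/\mu_J$.
\end{proof}

\subsection{Construction of different solutions}

\begin{proof}[Proof of Theorem \ref{thm:non}]
Let $0<\kappa\le1/T$, $I=\lceil1/(\kappa T)\rceil$ and $N_n=\lfloor\kappa T/\mu_n\rfloor$. Choose $I$ families of $N_n$ points each. All the points are independent, uniformly distributed in $D_T$ and $\mathcal F_0$-measurable. For large $n$, we have $1/2\le IN_n\mu_n\le2$.

Place a seed at each point, and let $Z_n$ be the number of seeds that succeed. Seeds outside $[0,T/2]\times[1/4,3/4]$ count as failures. Lemmas \ref{lem:one} and \ref{lem:two} apply conditionally on $\mathcal F_0$, and the first one gives $c\le\E Z_n\le C$.

For two different seeds, $\PP(B_j\cap B_j'\neq\emptyset)\le CT_jr_j$. Using Lemma \ref{lem:two} with the smallest admissible $j$, and then \eqref{eq:summable}, we get
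\[
\PP(E\cap E')\le\frac{4\mu_n^2}{\mu_J}\Big(\frac1{\mu_J}+C\sum_{j>J}\frac{T_{j-1}r_{j-1}}{\mu_j}\Big)\le C\mu_n^2 .
\]
Hence $\E Z_n^2\le C$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:c0}
\PP(Z_n\ge1)\ge c_0>0\quad\text{for large }n,
\end{equation}
where $c_0$ does not depend on $\kappa$.

Let $\nu_n^i=\mu_n\sum\delta_{(s,y)}$, where the sum runs over the $i$-th family. Let $u_n^i\ge0$ solve
\[
\dd u_n^i=\partial_x^2(u_n^i)^m\dd t+\nu_n^i(\dd t)+\hat\sigma_n(u_n^i)\,\dd W,\qquad u_n^i(0)=0 .
\]
It is obtained by applying Proposition \ref{prop:solve} between consecutive seed times. By the comparison principle, $u_n^i$ dominates the solution $v$ of each seed in its family. Put $e(x)=\sin\pi x$, and note that $e\ge1/3$ on the support of every $\chi_j$. By \eqref{eq:chain} and \eqref{eq:c0},
\begin{equation}\label{eq:large}
\PP\Big(\max_{i\le I}\sup_{t\le T}(u_n^i(t),e)\ge\mu_J/6\Big)\ge c_0 .
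\end{equation}

By the law of large numbers, each $\nu_n^i$ converges to $\kappa\,\dd t\,\dd x$ in the sense of Lemma \ref{lem:compact}. That lemma provides non-negative solutions $u^1,\dots,u^I$ of $\Pi(0,\kappa)$, on one stochastic basis and with one noise. The event in \eqref{eq:large} is closed, so these solutions satisfy \eqref{eq:large} as well.

On the other hand, $(u^1(t),e)+\kappa(T-t)$ is a non-negative supermartingale. Therefore
\[
\PP\Big(\sup_{t\le T}(u^1(t),e)\ge\mu_J/6\Big)\le6\kappa T/\mu_J .
\]
If $\kappa<c_0\mu_J/(6T)$, the solutions $u^1,\dots,u^I$ cannot all coincide almost surely.
\end{proof}

\section{Auxiliary estimates}\label{sec:aux}

In this section we consider equations of the form
\begin{equation}\label{eq:aux}
\dd v=\partial_x^2(\Phi(v)-\Phi(a))\dd t+\nu(\dd t)+g\,\dd W,\qquad a\in[0,1].
\end{equation}
The source $\nu$ is a non-negative measure on $D_T$. It either has a bounded predictable density, or consists of finitely many $\mathcal F_0$-measurable atoms.

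\begin{lem}\label{lem:apriori}
Suppose that $\nu(D_T)\le L$, $\E\|v(0)\|_{L_2}^2\le L$ and $g^2\le L+2|v|^{m+1}$. Then, with $C=C(L,m,T)$ and for all $\ell\in(0,1]$,
\[
\E\sup_t\|v\|_{-1}^2+\E\int_{t,x}|v|^{m+1}\le C,\qquad\E\int_{t,x}|v-R_\ell v|^{m+1}\le C\ell^{1/2}.
\]
\end{lem}

\begin{proof}
Put $X=\sup_t\|v\|_{-1}$ and $Q=\E\int_{t,x}|v|^{m+1}$. The source, including its jumps, contributes at most $CX$ to \eqref{eq:energy}. Since $x(1-x)\le1/4$, taking expectations gives $Q\le C(1+\E X)$. The Burkholder--Davis--Gundy inequality gives $\E X^2\le C(1+Q)$. Together these prove the first bound.

For the second bound we use \eqref{eq:energyl}. Integration by parts shows that $(\Phi(R_\ell v),v-R_\ell v)\ge0$. Hence
\[
(\Phi(v),v-R_\ell v)\ge\int_x\Theta(v,R_\ell v)\ge c\int_x|v-R_\ell v|^{m+1}.
\]
The initial value contributes at most $L\ell^2$ to \eqref{eq:energyl}, and the It\^o correction at most $C\ell$. The source contributes at most $C\ell^{1/2}$, because $\|R_\ell v\|_{L_\infty}\le\ell^{-3/2}\|v\|_{-1}$. Finally,
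\[
|(\Phi(a),v-R_\ell v)|\le|(1-R_\ell1,v)|\le C\ell^{1/2}\|v\|_{L_2}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:compact}
Let Assumption \ref{as:growth} hold. For $i=1,\dots,I$, let $u_n^i$ solve \eqref{eq:aux} with $a=0$, initial value $\xi$, source $\nu_n^i$ and noise coefficient $g_n^i$. Suppose that $\nu_n^i(D_T)\le L$ and $\|g_n^i-\sigma(\cdot,u_n^i)\|_{L_\infty}\to0$. Suppose also that, for every $\psi\in C(\overline D)$,
\[
\sup_{t\le T}\Big|\int_{[0,t]\times D}\psi\,\dd\nu_n^i-\int_0^t(f,\psi)\dd s\Big|\to0\quad\text{in probability}.
\]
Then a subsequence of $(\xi,W,u_n^1,\dots,u_n^I)$ converges in law, each $u_n^i$ being taken in $L_{m+1}(D_T)$. The limits $u^1,\dots,u^I$ solve $\Pi(\xi,f)$ on a common stochastic basis. The variables $\sup_t(u_n^i(t),\sin\pi x)$ converge jointly with them.
\end{lem}

\begin{proof}
We omit the index $i$, and put $e_k(x)=\sin k\pi x$. By the equation and Lemma \ref{lem:apriori}, the process $(u_n,e_k)$ is the sum of two terms. The first has an initial value and a total variation that are bounded in expectation. The second is a martingale bounded in $L_2(\Omega)$. Hence the laws of $(u_n,e_k)$ are tight in $L_{m+1}(0,T)$.

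For fixed $\ell$, the bound in $H^{-1}$ controls the tail of the sine series of $R_\ell u_n$, uniformly in $n$ and $t$. So $(R_\ell u_n)$ is tight in $L_{m+1}(D_T)$. The second bound of Lemma \ref{lem:apriori} then shows that $(u_n)$ is tight in this space.

Pass to a subsequence and to a Skorokhod representation. Then $u_n\to u$ in $L_{m+1}(D_T)$ almost surely. Consequently $\Phi(u_n)\to\Phi(u)$ in $L_1(D_T)$, and $\sigma(\cdot,u_n)\to\sigma(\cdot,u)$ in $L_2(D_T)$. Independence of the increments of the noise from the past is preserved in the limit. Thus the limit noise is a cylindrical Wiener process for the filtration generated by all the limit variables.

If the Wiener processes converge uniformly and the integrands converge in $L_2(0,T)$, both in probability, then the stochastic integrals converge in probability \cite[Lemma 2.1]{DGHT}. Here this convergence is uniform in time, since the quadratic variations converge uniformly to a continuous limit. Hence $u$ satisfies the weak formulation, and $(u_n,e_1)\to(u,e_1)$ uniformly in time, in probability. By Fatou's lemma, $u\in L_{m+1}(\Omega_T\times D)$, so $u$ has a continuous $H^{-1}$-valued version.
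\end{proof}

\end{document}
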